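\documentclass[12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\newcommand{\hgt}{\mathop{\rm ht}\nolimits}

\newtheorem{lem}{\sc Lemma}
\newtheorem{prop}[lem]{\sc Proposition}
\newtheorem{cor}[lem]{\sc Corollary}
\newtheorem{thm}[lem]{\sc Theorem}
\newtheorem{df}[lem]{\sc Definition}

\begin{document}

\title{Graphs of monomials and a polynomial bound\\ for the Shirshov height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
By Shirshov's height theorem, an algebra with $l$ generators and a polynomial identity of degree $n$ is spanned by products of a bounded number of powers of words of length less than $n$. Belov and Kharitonov showed that $l\,n^{O(\log n)}$ powers are enough. We encode monomials by directed labeled graphs, using the Robinson--Schensted--Knuth correspondence, and count the graphs. This gives the polynomial bound $O(l\,n^4\log n)$, over any commutative ring of scalars. If words of length less than $2n$ are allowed, the bound is $O(l\,n^3\log n)$.

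For the algebra of $l\geq 2$ generic $m$-by-$m$ matrices we obtain the height $O(l\,m^2\log m)$ over the words of length less than $2m$. This is best possible up to the logarithm.
\end{abstract}

\footnotetext{{\it 2020 Mathematics Subject Classification:} Primary 16R10; Secondary 05C20, 05E10, 68R15.}

\footnotetext{{\it Keywords:} polynomial identity, Shirshov height, directed graph, RSK correspondence, nil algebra.}

\section{Introduction.}

Let $\Lambda$ be a commutative ring and let $A$ be an associative $\Lambda$--algebra generated by $x_1,\dots,x_l$. A word in the generators has {\it height} at most $h$ over a set of words $Y$ if it can be written as $u_1^{e_1}u_2^{e_2}\cdots u_h^{e_h}$ with $u_i\in Y$ and $e_i\geq 0$. The height of $A$ over $Y$ is the least $h$ for which such words span $A$. We write $\hgt_r(A)$ for the height of $A$ over the set of all words of length less than $r$.

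Suppose that $A$ satisfies an identity
\begin{equation}\label{identity}
z_1z_2\cdots z_n=\sum_{1\neq\sigma\in S_n}a_\sigma z_{\sigma(1)}z_{\sigma(2)}\cdots z_{\sigma(n)},\qquad a_\sigma\in\Lambda,\quad n\geq 2.
\end{equation}
Over a field, every nontrivial polynomial identity of degree $n$ has a consequence of this form. Shirshov \cite{Sh} proved in 1957 that $\hgt_n(A)$ is bounded by a function of $l$ and $n$. His theorem implies the positive solution of the Kurosh problem for PI-algebras and the finiteness of their Gelfand--Kirillov dimension, and any estimate for the height makes these statements quantitative.

We recall what is known about the size of this function. Shirshov's proof gives only a recursive bound. Kolotov \cite{Ko} obtained a doubly exponential bound and Belov \cite{Be} an exponential one. Belov and Kharitonov \cite{BK}, building on Latyshev's use of Dilworth's theorem \cite{La}, proved that
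\begin{equation}\label{BK bound}
\hgt_n(A)\leq 2^{87}\, l\, n^{12\log_3n+48}.
\end{equation}
In the other direction, generic matrices show that for $l\geq2$ the height can be at least
\begin{equation}\label{lower bound}
(l-1)\lfloor n/2\rfloor^2+1.
\end{equation}
For the related problem of the nilpotency index of algebras satisfying $z^n=0$ over an infinite field, Domokos \cite{Do} derived the bound $(l+2)n^4$ from work of Derksen and Makam \cite{DM} on matrix invariants. For the height itself, to our knowledge, (\ref{BK bound}) is the best estimate so far, and it has remained open whether there is a bound polynomial in $l$ and $n$.

We show that there is. By Theorem \ref{main}, every algebra with $l$ generators that satisfies (\ref{identity}) has
\begin{equation}\label{our bound}
\hgt_n(A)\leq 1600\,(l+1)\,n^4\lceil\log_2n\rceil,
\end{equation}
and, if slightly longer words are allowed,
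\begin{equation}\label{our second bound}
\hgt_{2n}(A)\leq 320\,(l+1)\,n^3\lceil\log_2n\rceil .
\end{equation}

The starting point is an idea of Haile and Natapov \cite{HN}. They represent a monomial, modulo the graded identities of a matrix algebra, by a directed labeled graph on a fixed set of vertices, and they estimate codimensions by counting balanced graphs. What matters for us in such a count is that a variable occurring once contributes only the choice of one edge, while a variable occurring many times contributes only a list of edge multiplicities.

For an arbitrary identity there are no matrix units to supply the vertices. In Section \ref{section:graph} we take the rows of certain Young tableaux as vertices instead. The model for this is Sturmfels' use of the Robinson--Schensted--Knuth correspondence for determinantal rings \cite{St}. The layered graphs that result are a combinatorial analogue of Nisan's branching programs \cite{Ni}. In Section \ref{section:height} we show that a word whose periodicity breaks down often gives rise to more monomials than there are graphs. As in Regev's counting argument \cite{Re}, this forces an identity, and we use that identity to rewrite the word in terms of smaller words.

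Two limitations should be mentioned. We do not determine the exact power of $n$: there is a factor of order $n\log n$ between (\ref{lower bound}) and (\ref{our second bound}). Also, the estimate (\ref{BK bound}) holds for every word that does not contain $n$ consecutive lexicographically decreasing factors. We work with a smaller spanning set and make no claim about all such words.

We close with two further results. One is a polynomial bound for the nilpotency index of nil rings. The other concerns the algebra $R_{m,l}$ of $l\geq 2$ generic $m$-by-$m$ matrices, $m\geq 2$. Here the graphs are ordinary graphs with an Eulerian path, and they determine the height up to a logarithmic factor:
$$(l-1)m^2+1\leq \hgt_{2m}(R_{m,l})\leq 50\,l\,m^2\lceil\log_2m\rceil .$$

\section{Framed monomials and their graphs.}\label{section:graph}

Let $F$ be a field and let $X=\{x_1,\dots,x_l\}$. We work in the free $F$--algebra without unit on $X$ and further variables $y_0,y_1,\dots$. Let $I$ be a $T$--ideal of this algebra which is homogeneous with respect to total degree. We write $|v|$ for the length of a word $v$, and $[n]=\{1,\dots,n\}$.

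\begin{df}
For $s,k\geq1$ let $c_I(s,k)$ be the dimension, modulo $I$, of the span of the monomials
$$y_0v_1y_1v_2\cdots y_{s-1}v_sy_s,$$
where $v_1,\dots,v_s$ are words in $X$ of length at most $k$.
\end{df}

In the rest of this section $I$ is the $T$--ideal generated by an identity (\ref{identity}) with coefficients in $F$, and $s$ and $k$ are fixed. Our aim is an upper bound for $c_I(s,k)$.

To give all the $v_i$ the same length we add a blank letter $x_0$ and put $\Sigma=\{x_0,x_1,\dots,x_l\}$. A {\it framed monomial} is a word
$$y_0v_1y_{\pi(1)}v_2\cdots y_{\pi(s-1)}v_sy_s,\qquad v_i\in\Sigma^k,\quad \pi\in S_{s-1}.$$
Its {\it value} is the monomial obtained by erasing the blanks. Its {\it blocks} are its $s$ factors of length $k+2$ which begin and end with one of the $y_i$. The set of blocks determines the framed monomial, since we can chain the blocks together starting from $y_0$.

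Let $b=b_0b_1\cdots b_{k+1}$ be a block and let $0\leq j\leq k$. We call $b_0\cdots b_j$ the {\it $j$--head} and $b_{j+1}\cdots b_{k+1}$ the {\it $j$--tail} of $b$. Letters in the same position are compared by their subscripts. Tails are ordered lexicographically from left to right, and heads are ordered lexicographically {\it from right to left}. So on both sides the letter nearest to the cut is the most significant one.

\begin{df}
A framed monomial is {\rm reduced} if there is no $j$, $0\leq j\leq k$, for which some $n+1$ of its blocks can be listed with strictly increasing $j$--heads and strictly decreasing $j$--tails.
\end{df}

\begin{prop}\label{prop:span}
Modulo $I$, the value of every framed monomial is a linear combination of values of reduced framed monomials.
\end{prop}

\begin{proof}
Identify each letter with its subscript and fix an integer $N>\max(l,s)$. Define the weight of a block by
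$$E(b)=\sum_{0\leq i<i'\leq k+1}N^{i-i'}\,b_i\,b_{i'},$$
and the weight of a framed monomial as the sum of the weights of its blocks. For a given $j$ put
$$\lambda(b)=\sum_{i\leq j}N^ib_i,\qquad \rho(b)=\sum_{i>j}N^{-i}b_i.$$
These are strictly increasing functions of the $j$--head and of the $j$--tail, respectively. Moreover $E(b)$ is the sum of $\lambda(b)\rho(b)$, a term depending only on the $j$--head, and a term depending only on the $j$--tail.

Suppose that $W$ is not reduced, and choose $j$ and $n+1$ blocks which show this. Cut each of these blocks between its $j$--head and its $j$--tail. This gives a factorization $W=W_0W_1\cdots W_nW_{n+1}$. The cuts lie in different blocks, so every $W_i$ contains one of the letters $y_0,\dots,y_s$ and remains nonempty when the blanks are erased. By (\ref{identity}), the value of $W$ is congruent to a linear combination of the values of
$$W^\sigma=W_0W_{\sigma(1)}\cdots W_{\sigma(n)}W_{n+1},\qquad \sigma\neq1.$$

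Each $W^\sigma$ is a framed monomial. Its blocks are the uncut blocks of $W$, together with the $n+1$ chosen heads joined to the $n+1$ chosen tails by a matching different from the one in $W$. In $W$ the numbers $\lambda$ and $\rho$ were matched in strictly opposite orders. By the rearrangement inequality, $W^\sigma$ has strictly greater weight than $W$. There are only finitely many framed monomials, so the proposition follows by downward induction on the weight.
\end{proof}

We next recall the facts about tableaux that we need. They can be found in \cite[Chapters 2--4]{Fu}. For a word $w$ in a totally ordered alphabet, $P(w)$ denotes the semistandard tableau obtained from $w$ by row insertion.

\smallskip
(a) The number of rows of $P(w)$ is the greatest length of a strictly decreasing subsequence of $w$.

\smallskip
(b) The relation $P(w)=P(w')$, which is Knuth equivalence, is compatible with concatenation. It is also preserved if we erase from both words all letters outside a given interval of the alphabet.

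\smallskip
Let $U$ and $V$ be finite totally ordered sets. A {\it table} on $U\times V$ is a finite multiset $M$ of elements of $U\times V$. Its {\it word} is obtained by listing the pairs $(u,v)$ in lexicographic order and reading the second coordinates. Let $P(M)$ be the insertion tableau of this word, and let $Q(M)$ be the recording tableau, filled with the first coordinates.

\smallskip
(c) The Robinson--Schensted--Knuth correspondence $M\mapsto(P(M),Q(M))$ is a bijection from the tables on $U\times V$ to the pairs of semistandard tableaux of the same shape with entries in $V$ and in $U$, respectively.

\smallskip
By (a), the number of rows of $P(M)$ is the greatest number of pairs of $M$ that can be listed with $u$ strictly increasing and $v$ strictly decreasing. We call this number the {\it width} of $M$. The following lemma is the reason for reading heads from right to left.

\begin{lem}\label{lem:regroup}
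Let $M$ and $M'$ be tables on $U\times(V\times Z)$ and $U'\times(V\times Z)$, where $V\times Z$ is ordered lexicographically, and suppose that $P(M)=P(M')$. Regroup them as tables $\overline M$ on $(U\times V)\times Z$ and $\overline{M'}$ on $(U'\times V)\times Z$. Here the pairs $(u,v)$ are compared first by $v$, in any fixed total order on $V$, and then by $u$. Then $P(\overline M)=P(\overline{M'})$.
\end{lem}

\begin{proof}
For $v\in V$ list the triples $(u,v,z)$ of $M$ in the lexicographic order of $(u,z)$, and let $w_v$ be the word formed by their last coordinates. Define $w'_v$ from $M'$ in the same way. The set $\{v\}\times Z$ is an interval of $V\times Z$, and $w_v$ is the restriction of the word of $M$ to this interval, with $(v,z)$ renamed $z$. Hence $P(w_v)=P(w_v')$ by (b). The words of $\overline M$ and $\overline{M'}$ are the concatenations of the $w_v$ and of the $w'_v$, taken in the chosen order on $V$. A second application of (b) finishes the proof.
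\end{proof}

We can now construct the graph of a reduced framed monomial $W$. Let $U_0=\{y_0,\dots,y_s\}$. For $1\leq j\leq k$ let $U_j=[n]\times\Sigma$, ordered first by the letter and then by the number. For $0\leq j\leq k$ let $Z_j=\Sigma^{k-j}\times\{y_0,\dots,y_s\}$, ordered lexicographically.

If $j\leq i\leq k$, a table on $U_j\times Z_j$ may be regrouped as a table on $(U_j\times\Sigma^{i-j})\times Z_i$, with the first factor ordered from right to left. We call the original table {\it narrow} if these regrouped tables have width at most $n$ for all $i=j,\dots,k$. The blocks of $W$ form a table $M_0$ on $U_0\times Z_0$, and $M_0$ is narrow because $W$ is reduced.

Suppose that a narrow table $M_j$ on $U_j\times Z_j$ with $s$ elements has been defined. Put $P_j=P(M_j)$ and $Q_j=Q(M_j)$. These tableaux have $s$ boxes and at most $n$ rows. If $j<k$, let $T_j$ be the tableau of the same shape whose $t$-th row is filled with the number $t$. By (c) there is a unique table $M_j'$ on $[n]\times Z_j$ with
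$$P(M'_j)=P_j,\qquad Q(M_j')=T_j.$$
Since $Z_j=\Sigma\times Z_{j+1}$, we may regroup $M'_j$ as a table $M_{j+1}$ on $U_{j+1}\times Z_{j+1}$. For $j<i\leq k$ apply Lemma \ref{lem:regroup} to $M_j$ and $M_j'$, with $V=\Sigma^{i-j}$ and $Z=Z_i$, and with the right-to-left order on $V$ after regrouping. It shows that the $i$-th regrouped tables of $M_j$ and of $M_{j+1}$ have the same width. So $M_{j+1}$ is narrow, and the construction continues up to $j=k$.

The {\it graph} of $W$ has the vertices $(j,t)$ with $0\leq j\leq k$ and $t\in[n]$, together with a source and a sink. Its edges are as follows.

\smallskip
1. For $1\leq j\leq k$, each entry $(t,x)$ in row $t'$ of $Q_j$ gives an edge labeled $x$ from $(j-1,t)$ to $(j,t')$.

\smallskip
2. The entries of $Q_0$ are $y_0,\dots,y_{s-1}$ and the entries of $P_k$ are $y_1,\dots,y_s$, each occurring once. For each $i$ there is one edge labeled $y_i$. It starts at $(k,t)$ if $y_i$ lies in row $t$ of $P_k$, and it ends at $(0,t')$ if $y_i$ lies in row $t'$ of $Q_0$. The edge $y_0$ starts at the source and the edge $y_s$ ends at the sink.

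\smallskip
The number of edges entering $(j,t)$ and the number leaving it are both equal to the length of row $t$ of $P_j$. In the language of \cite{HN}, the graph has an Eulerian pseudo-path from the source to the sink. It need not be connected. For example, let $n=s=2$, $k=1$ and $W=y_0x_2y_1x_1y_2$. All the tableaux are single columns. The graph consists of the path $y_0x_2y_2$ through $(0,1)$ and $(1,2)$, and the cycle $x_1y_1$ through $(0,2)$ and $(1,1)$. Nevertheless no information is lost.

\begin{prop}\label{prop:injective}
A reduced framed monomial is determined by its graph.
\end{prop}

\begin{proof}
A semistandard tableau is determined by the multiset of entries in each of its rows. So the graph determines $Q_0,\dots,Q_k$ and $P_k$. By (c) it determines $M_k$. If $M_{j+1}$ is known, then so are $M_j'$ and $P_j=P(M_j')$, and the pair $(P_j,Q_j)$ gives $M_j$. In this way we recover $M_0$, which is the set of blocks.
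\end{proof}

\begin{thm}\label{thm:count}
Let $I$ be generated by the identity (\ref{identity}) and let $D=(l+1)n^2$. Then
$$c_I(s,k)\leq n^{2s}\binom{s+D}{D}^k .$$
\end{thm}

\begin{proof}
By Propositions \ref{prop:span} and \ref{prop:injective} it is enough to count the possible graphs. There are $n$ choices for each of the edges $y_0$ and $y_s$, and $n^2$ choices for each of $y_1,\dots,y_{s-1}$. For each $j=1,\dots,k$, the edges coming from $Q_j$ form a multiset of $s$ triples $(t,x,t')$ chosen from a set of size $D$. The number of such multisets is $\binom{s+D-1}{D-1}\leq\binom{s+D}{D}$.
\end{proof}

\section{The height.}\label{section:height}

Let $I$ again be any homogeneous $T$--ideal over a field $F$. Order the words in $X$ of each given length lexicographically. A word is {\it normal} if it is not congruent modulo $I$ to a linear combination of smaller words of the same length. Modulo $I$, the normal words of each length span all words of that length. Every nonempty factor of a normal word is normal.

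For a word $w=w_0w_1\cdots w_{N-1}$ with letters $w_i$ we write
$$w[\alpha,\beta)=w_\alpha\cdots w_{\beta-1}.$$
The word $w$ has {\it period} $p\geq 1$ if $w_i=w_{i+p}$ whenever both letters exist. Fix an integer $r\geq3$. A {\it break} is a word of length $2r$ which has no period less than $r$. We first record a standard fact about words without breaks.

\begin{lem}\label{lem:periodic}
If no factor of $w$ is a break, then $w$ has height at most $3$ over the words of length less than $r$.
\end{lem}

\begin{proof}
If $|w|<2r$, then $|w|\leq 3(r-1)$ and the claim is clear. Otherwise $w[0,2r)$ has a period $p<r$. Suppose that $w[0,i)$ has period $p$, where $2r\leq i<|w|$. The factor of length $2r$ ending with $w_i$ has a period $q<r$, and it contains the position $i-p-q$. Hence
$$w_i=w_{i-q}=w_{i-q-p}=w_{i-p}.$$
By induction $w$ has period $p$. So $w=u^eu'$ with $|u'|<|u|=p$.
\end{proof}

The next proposition connects breaks with the numbers $c_I(s,k)$.

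\begin{prop}\label{prop:reduce}
Suppose that $c_I(s,4r)<r^{2s}$. Let $w$ be a word in $X$ which has breaks starting at positions $\gamma_1,\dots,\gamma_{2s}$, where $\gamma_1\geq r$ and $\gamma_{i+1}\geq\gamma_i+3r$. Then $w$ is not normal.
\end{prop}

\begin{proof}
Let $\tau(\alpha)=w[\alpha,|w|)$. Say that two positions $\alpha$ and $\alpha'$ are {\it separated before} $\delta$ if $w_{\alpha+d}\neq w_{\alpha'+d}$ for some $d\geq0$ with $\alpha+d<\delta$ and $\alpha'+d<\delta$. In that case the least such $d$ decides the lexicographic comparison of $\tau(\alpha)$ and $\tau(\alpha')$.

If $\alpha<\alpha'\leq\gamma_i$ and $\alpha'-\alpha<r$, then $\alpha$ and $\alpha'$ are separated before $\gamma_i+2r$. Indeed, otherwise the word $w[\alpha,\gamma_i+2r)$, which contains a break, would have period $\alpha'-\alpha$.

For $1\leq i\leq s$ consider the following two sets of $r$ consecutive positions:
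\begin{align*}
A_i&=\{\gamma_{2i-1}-r+1,\dots,\gamma_{2i-1}\},\\
B_i&=\{\gamma_{2i-1}+2r,\dots,\gamma_{2i-1}+3r-1\}.
\end{align*}
They occur in the order $A_1,B_1,\dots,A_s,B_s$ and lie strictly between $0$ and $|w|$. The breaks at $\gamma_{2i-1}$ and at $\gamma_{2i}$ show, respectively, that

\smallskip
(i) any two positions of $A_i$ are separated before $\min B_i$;

\smallskip
(ii) any two positions of $B_i$ are separated before $\min A_{i+1}$ if $i<s$, and before $|w|$ if $i=s$.

\smallskip
Order $A_i$ by putting $\alpha'\prec\alpha$ if $\tau(\alpha')<\tau(\alpha)$. Order $B_i$ in the opposite way, by putting $\beta'\prec\beta$ if $\tau(\beta')>\tau(\beta)$. Give
$$\Omega=A_1\times B_1\times\cdots\times A_s\times B_s$$
the resulting lexicographic order. To $\omega=(\alpha_1,\beta_1,\dots,\alpha_s,\beta_s)\in\Omega$ attach the monomial
$$m_\omega=y_0\,w[\alpha_1,\beta_1)\,y_1\,w[\alpha_2,\beta_2)\cdots y_{s-1}\,w[\alpha_s,\beta_s)\,y_s .$$
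We have $\beta_i-\alpha_i<4r$ and $|\Omega|=r^{2s}>c_I(s,4r)$. Therefore $\sum_\omega \xi_\omega m_\omega\in I$ for some scalars $\xi_\omega$, not all zero. Since $I$ is homogeneous, we may assume that all $m_\omega$ with $\xi_\omega\neq0$ have the same degree.

From now on let $\omega=(\alpha_1,\beta_1,\dots,\alpha_s,\beta_s)$ be the greatest element with $\xi_\omega\neq0$. Put $\beta_0=0$ and $\alpha_{s+1}=|w|$. For $0\leq i\leq s$ substitute the nonempty word $w[\beta_i,\alpha_{i+1})$ for $y_i$. Then $m_\omega$ becomes $w$. Let $\omega'=(\alpha'_1,\beta_1',\dots,\alpha_s',\beta_s')$ be any other element with $\xi_{\omega'}\neq0$. Then $m_{\omega'}$ becomes a word $w'$ of length $|w|$, and it suffices to show that $w'<w$. Consider the first coordinate in which $\omega'$ and $\omega$ differ.

Suppose first that it is $\alpha'_i\prec\alpha_i$. Then $w'$ begins with $w[0,\alpha_i)\,w[\alpha'_i,\beta_i')$, whereas $w=w[0,\alpha_i)\,\tau(\alpha_i)$. By (i), the first letter in which $\tau(\alpha_i')$ differs from $\tau(\alpha_i)$ lies within $w[\alpha'_i,\beta'_i)$. Since $\tau(\alpha_i')<\tau(\alpha_i)$, we get $w'<w$.

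Suppose next that it is $\beta'_i\prec\beta_i$. Then $w'$ begins with $w[0,\beta_i')\,w[\beta_i,\alpha_{i+1})$, whereas $w=w[0,\beta'_i)\,\tau(\beta_i')$. By (ii), the first letter in which $\tau(\beta_i)$ differs from $\tau(\beta_i')$ lies within $w[\beta_i,\alpha_{i+1})$. Since $\tau(\beta_i)<\tau(\beta_i')$, we again get $w'<w$.
\end{proof}

\begin{cor}\label{cor:criterion}
If $r\geq 3$ and $c_I(s,4r)<r^{2s}$, then every normal word has height at most $10s$ over the words of length less than $r$.
\end{cor}

\begin{proof}
Let $w$ be normal and put $\delta_1=r$. Given $\delta_i$, let $\gamma_i$ be the least position $\geq\delta_i$ at which a break starts, if there is one, and put $\delta_{i+1}=\gamma_i+3r$. By Proposition \ref{prop:reduce} this process finds some number $g\leq 2s-1$ of breaks. Cut $w$ at the positions
$$\delta_1,\quad \gamma_1+2r-1,\quad \delta_2,\quad \dots,\quad \gamma_g+2r-1,\quad \delta_{g+1},$$
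replacing the last of them by $|w|$ if it exceeds $|w|$.

The pieces are alternately of two kinds, and there are $g+1$ of each kind. Those of the first kind have length at most $r+1\leq 2(r-1)$, so they have height at most $2$. Those of the second kind contain no break, by the choice of the $\gamma_i$, so they have height at most $3$ by Lemma \ref{lem:periodic}. The total is at most $5(g+1)\leq 10s$.
\end{proof}

To pass to words of length less than $n$ we use a classical observation, which goes back to Shirshov. A word is {\it primitive} if it is not a power of a shorter word.

\begin{lem}\label{lem:long period}
Suppose that the identity (\ref{identity}) holds modulo $I$. If $u$ is primitive and $|u|\geq n$, then $u^{2n}$ is not normal.
\end{lem}

\begin{proof}
The cyclic shifts of $u$ are distinct, so we can choose $n$ of them with $u_1>u_2>\dots>u_n$. Choose an occurrence of $u_i$ in the $i$-th factor of $u^{2n}=u^2u^2\cdots u^2$. This gives a factorization $u^{2n}=W_0W_1\cdots W_n$ in which $W_i$ begins with $u_i$ for $1\leq i\leq n$. Every nontrivial permutation of $W_1,\dots,W_n$ yields a smaller word, so the claim follows from (\ref{identity}).
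\end{proof}

Combining these results with the count of graphs gives our main theorem.

\begin{thm}\label{main}
Let $\Lambda$ be a commutative ring and let $A$ be a $\Lambda$--algebra with $l$ generators which satisfies an identity (\ref{identity}) of degree $n\geq2$. Then
\begin{align*}
\hgt_{2n}(A)&\leq 320\,(l+1)\,n^3\lceil\log_2n\rceil,\\
\hgt_{n}(A)&\leq 1600\,(l+1)\,n^4\lceil\log_2n\rceil.
\end{align*}
More precisely, in each case every word in the generators is a linear combination of words of the same length whose height satisfies the stated bound.
\end{thm}

\begin{proof}
Assume first that $\Lambda=F$ is a field, and let $I$ be the $T$--ideal generated by (\ref{identity}). Put
$$L=\lceil\log_2n\rceil,\qquad D=(l+1)n^2,\qquad r=2n,\qquad s=32nLD.$$
We use the elementary estimate
\begin{equation}\label{binomial}
\binom{a+D}{D}\leq\Bigl(3\Bigl(\frac aD+1\Bigr)\Bigr)^D .
\end{equation}
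Since $n\leq2^L$ and $L\leq 2^{L-1}$, we have $3(32nL+1)<2^7nL\leq 2^{2L+6}\leq 2^{8L}$. Theorem \ref{thm:count} with $k=4r=8n$ now gives
$$c_I(s,4r)\leq n^{2s}\bigl(3(32nL+1)\bigr)^{8nD}<n^{2s}\,2^{64nLD}=n^{2s}\,4^s=r^{2s}.$$
By Corollary \ref{cor:criterion}, every normal word is a product of at most $10s$ powers $u^e$ with $|u|<2n$. This is the first bound.

In such a product we may take every $u$ to be primitive. If $|u|\geq n$, then $e<2n$ by Lemma \ref{lem:long period}. So $u^e$ has length at most $(2n-1)^2=4n(n-1)+1$, and it is a product of at most $4n+1\leq5n$ words of length less than $n$. Thus every normal word has height at most $50ns$ over the words of length less than $n$. This is the second bound.

Now let $\Lambda$ be arbitrary. Let $R$ be the free $\Lambda$--algebra without unit on $X$ modulo the identity (\ref{identity}). Its component $R_N$ of degree $N$ is a finitely generated $\Lambda$--module. Fix one of the two bounds, and let $H_N\subseteq R_N$ be the span of the words of length $N$ which satisfy it. Let $\mathfrak m$ be a maximal ideal of $\Lambda$. Since (\ref{identity}) is multilinear, $R/\mathfrak mR$ is the algebra defined by the same identity over the field $\Lambda/\mathfrak m$. By the case of a field, $R_N=H_N+\mathfrak mR_N$. As this holds for every $\mathfrak m$, Nakayama's lemma gives $R_N=H_N$. Applying the natural map $R\to A$ completes the proof.
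\end{proof}

Zelmanov asked whether the nilpotency index of a two-generated ring with the identity $z^n=0$ grows exponentially in $n$. Belov and Kharitonov \cite{BK} answered this with a bound of the form $l\,n^{O(\log n)}$. Theorem \ref{main} gives a polynomial bound.

\begin{cor}
Let $A$ be an algebra without unit as in Theorem \ref{main}. Suppose that $u^d=0$ in $A$ for every word $u$ with $0<|u|<2n$. Then $A^N=0$ for
$$N=640\,(l+1)\,d\,n^4\lceil\log_2n\rceil.$$
In particular, every ring with $l$ generators and the identity $z^n=0$, $n\geq 2$, is nilpotent of index at most $640\,(l+1)\,n^5\lceil\log_2n\rceil$.
\end{cor}

\begin{proof}
Let $h$ be the first bound in Theorem \ref{main}. A product of $h$ powers $u^e$ with $|u|<2n$ and $e<d$ has length less than $2ndh=N$. Hence every word of length at least $N$ is zero in $A$. For the last statement take $\Lambda=\mathbb Z$ and $d=n$, and note that the full linearization of $z^n=0$ is $\sum_{\sigma\in S_n}z_{\sigma(1)}\cdots z_{\sigma(n)}=0$.
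\end{proof}

For the identity $z^n=0$ over an infinite field the bound of Domokos \cite{Do} is smaller. The corollary, however, allows any ring of scalars, and its first statement assumes nilpotency only of the short words.

Finally we turn to matrices. No tableaux are needed here, because the matrix indices serve as vertices, as in \cite{HN}. One set of vertices then replaces all the layers, and the count is nearly sharp.

\begin{thm}\label{thm:matrices}
Let $l,m\geq2$ and let $R_{m,l}$ be the algebra generated by $l$ generic $m$-by-$m$ matrices over a field $F$. Then
$$(l-1)m^2+1\leq\hgt_{2m}(R_{m,l})\leq 50\,l\,m^2\lceil\log_2m\rceil .$$
The lower bound holds for the height over every finite set of words.
\end{thm}

\begin{proof}
Let $I$ be the homogeneous $T$--ideal of polynomials which vanish when the variables are replaced by independent generic $m$-by-$m$ matrices. Regard the $(p,q)$ entry of the generic matrix of a variable as an edge from $p$ to $q$, labeled by that variable. A commutative monomial in the entries is then a directed labeled graph on the vertex set $[m]$.

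The $(p,q)$ entry of $y_0v_1y_1\cdots v_sy_s$ is a sum of graphs in which this word labels an Eulerian path from $p$ to $q$. The vertices $p$ and $q$ can be read off from the edges $y_0$ and $y_s$. So $c_I(s,k)$ is at most the number of graphs with one edge for each of $y_0,\dots,y_s$ and at most $sk$ edges labeled by $X$. With $D=lm^2$ this gives
$$c_I(s,k)\leq m^{2s+2}\binom{sk+D}{D}.$$
Put $L=\lceil\log_2m\rceil$, $r=2m$ and $s=5LD$. We have $m^2\leq2^D$ and
$$6(40mL+1)<2^8mL\leq 2^{2L+7}\leq2^{10L}.$$
Hence, by (\ref{binomial}),
$$c_I(s,4r)\leq m^{2s}\bigl(6(40mL+1)\bigr)^D<m^{2s}\,2^{10LD}=r^{2s}.$$
The upper bound follows from Corollary \ref{cor:criterion}.

The lower bound is well known. For a finite set $Y$ there are at most $|Y|^h(N+1)^h$ words of length at most $N$ and height at most $h$ over $Y$. Since $R_{m,l}$ is graded by the length of words, its height over $Y$ is at least its Gelfand--Kirillov dimension. By a theorem of Procesi this dimension is $(l-1)m^2+1$; see \cite[Chapter 10]{KL}.
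\end{proof}

By the Amitsur--Levitzki theorem $R_{m,l}$ satisfies an identity (\ref{identity}) for every $n\geq2m$. This accounts for (\ref{lower bound}), and shows that the power of $n$ in Theorem \ref{main} cannot be brought below $2$.

\end{document}
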